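\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ord}{ord}

\title{The Neukirch--Uchida Theorem for Filtered $p$-Ramified Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove a local--global principle for Galois groups of number fields with restricted ramification. Suppose that ramification is allowed above one rational prime $p$. We show that an isomorphism between two such groups comes from an isomorphism of fields as soon as its restrictions to the decomposition groups at $p$ do. It follows that the \'etale fundamental group of $\Spec\cO_K[1/p]$, together with its ramification filtrations at $p$, determines $K$ functorially. The filtrations need only be known up to a bounded shift. The result holds for every $K$ and every $p$, and for many maximal pro-$p$ quotients as well.

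The proof uses no Frobenius elements away from $p$ and no unproved conjecture. The role of Chebotarev's theorem is played by a $p$-adic Torelli theorem, which recovers an irreducible Artin representation from the logarithms and valuations of its $p$-units. We do not know how to remove the hypothesis on the filtrations.
\end{abstract}

\tableofcontents

\chapter{Introduction}

This paper is about recovering a number field from a Galois group. The theorem of Neukirch and Uchida \cite{Neu,Uch} says that every isomorphism between absolute Galois groups of number fields comes from a unique isomorphism of fields. In geometric language it concerns the generic point of an arithmetic curve. One would like to have it for the curve itself, that is, for the group
\[G_{K,S}=\Gal(K_S/K)=\pi_1(\Spec\cO_{K,S}),\]
where $S$ is a finite set of places containing those above $p$ and $\infty$, and $K_S$ is the maximal extension of $K$ unramified outside $S$. Tamagawa proved the analogous statement for affine hyperbolic curves over finite fields \cite{Tam}. For number fields the problem is open; see \cite{Iv1} for a discussion.

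We show that the problem is local at $p$: an isomorphism of these groups is induced by a field isomorphism if and only if this is so on the decomposition groups above $p$. As a consequence we obtain the Neukirch--Uchida theorem for $G_{K,S}$ equipped with its ramification filtrations at $p$. This is the global counterpart of Mochizuki's theorem that a $p$-adic field is determined by its filtered Galois group \cite{Moc}.

We should say at once that we do not solve the unfiltered problem. What remains of it is to show that an isomorphism of the bare groups matches the places above $p$ and moves their ramification filtrations by a bounded amount.

\section{The method of Neukirch and Uchida}

It is helpful to see where the classical proof uses infinitely many primes. A full account is in \cite[Chapter XII]{NSW}. Given an isomorphism $\alpha$ of absolute Galois groups, one proceeds as follows.
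\begin{description}
\item[1] Show that $\alpha$ matches decomposition groups, and hence primes.
\item[2] Deduce from Chebotarev's theorem that corresponding extensions give rise to isomorphic Artin representations of $\Gal(\Qb/\Q)$.
\item[3] Apply the second step to suitable auxiliary extensions to produce an isomorphism of fields.
\end{description}
When $S$ is finite, the first step can at best see the primes in $S$, and then the second step has nothing to work with.

Our replacement for it is a period. Class field theory reads off, from the Galois group and its decomposition groups at $p$, the position of the global $p$-units inside the local multiplicative groups. This is a linear subspace whose coordinates are $p$-adic logarithms of algebraic numbers. If two different Artin representations had the same period, there would be a matrix of logarithms with rank about half its size, and this is exactly the threshold of the theorem of Waldschmidt and Roy. Units alone reach the threshold without crossing it. A single place above $p$ that splits in the auxiliary extension supplies one more column, and that is enough.

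\section{Main results}

\subsection{Artin representations}

Fix an embedding $\Qb\subset\Qb_p$. Let $\Gamma=\Gal(\Qb/\Q)$, let $\Delta\subset\Gamma$ be the resulting decomposition group, and let $c\in\Gamma$ be a complex conjugation. To an Artin representation $W$ of $\Gamma$ over $\Qb$ we attach its \emph{period space}
\[\Per(W)\subseteq\Hom_{\Qb}(W,\Qb_p)^{2},\]
spanned by the logarithms and valuations of the $p$-units of type $W$ (Definition \ref{perdef}).

\begin{thm*}[Theorem \ref{torelli}]
Let $W$ and $W'$ be nontrivial irreducible Artin representations with $\dim W^{c}\le\frac12\dim W$ and $W^{\Delta}\ne0$. If some $\Qb$-linear isomorphism $W\to W'$ identifies the period spaces, then $W$ and $W'$ are isomorphic as representations of $\Gamma$.
\end{thm*}

\subsection{Galois groups}

Let $\Omega/K$ and $\Omega'/K'$ be Galois extensions of number fields, possibly infinite, with groups $G$ and $G'$, and let $\alpha\colon G\to G'$ be an isomorphism of profinite groups. We call $\alpha$ \emph{geometric} if there is a field isomorphism $\sigma\colon\Omega\to\Omega'$ with $\alpha(g)=\sigma g\sigma^{-1}$ for all $g$. Such a $\sigma$ carries $K$ onto $K'$.

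A \emph{matching} for $\alpha$ is a bijection $w\mapsto w'$ between the places of $\Omega$ and of $\Omega'$ above $p$ such that $(gw)'=\alpha(g)w'$. It forces $\alpha$ to carry the decomposition group $D_w$ onto $D_{w'}$.
\begin{itemize}
\item We say that $\alpha$ is \emph{locally geometric at $p$} if it has a matching for which each map $D_w\to D_{w'}$ is induced by a $\Q_p$-algebra isomorphism $\Omega_w\to\Omega'_{w'}$.
\item We say that $\alpha$ has \emph{bounded distortion at $p$} if it has a matching for which, for some $C\ge0$, the upper ramification groups satisfy
\[\alpha(D_w^{u+C})\subseteq D_{w'}^{u},\qquad \alpha^{-1}(D_{w'}^{u+C})\subseteq D_w^{u}\qquad\text{for all $w\mid p$ and all $u\ge0$.}\]
\end{itemize}

\begin{thm*}[Theorem \ref{main} and Proposition \ref{KS}]
Let $K$ and $K'$ be number fields, and let $S$ and $S'$ be sets of places, finite or not, containing the places above $p$ and $\infty$. For an isomorphism $\alpha\colon G_{K,S}\to G_{K',S'}$ the following are equivalent.
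\begin{description}
\item[(1)] $\alpha$ is geometric.
\item[(2)] $\alpha$ is locally geometric at $p$.
\item[(3)] $\alpha$ has bounded distortion at $p$.
\end{description}
The field isomorphism in \textup{(1)} is unique.
\end{thm*}

The same holds for the maximal pro-$p$ quotients, provided that each base field is totally imaginary, contains $\mu_p$, and has all its local degrees at $p$ less than half its degree (Proposition \ref{prop}). One consequence involves no filtrations at all.

\begin{thm*}[Corollary \ref{hasse}]
Let $K$ be totally imaginary. An automorphism of $G_{K,S}$ that agrees on each decomposition group above $p$ with some inner automorphism of $G_{K,S}$ is inner.
\end{thm*}

\subsection{Related results}

The reconstruction theorems for $G_{K,S}$ that we know in the literature need $S$ to be large. Ivanov treats stable sets \cite{Iv3}, and Shimizu treats sets of positive upper Dirichlet density under further hypotheses \cite{Sh1,Sh2}. For finite $S$ with two invertible primes, Ivanov shows that the decomposition groups in $S$ carry the same information as the cyclotomic character \cite{Iv1}. In \cite{Iv2} he gives a conditional reconstruction of decomposition groups from the additional datum of regulators. Other quotients of the absolute Galois group, ramified at infinitely many primes, are studied in \cite{Sh3,KSh,ProP}; the last of these proves a pro-$p$ theorem under the weak $p$-adic Schanuel conjecture.

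Several of our ingredients have clear precedents. Applying the Waldschmidt--Roy bound to isotypic pieces of a unit group goes back to Laurent \cite{Lau} and Roy \cite{Roy}, and Maksoud \cite{Mak} does this for $p$-units. These authors bound the rank of one regulator, whereas we compare two. The idea of recognizing a field from an induced character is taken from Cornelissen, de Smit, Li, Marcolli and Smit \cite{CdS}, and the rank of the group of $\Z_p$-extensions already plays a part in \cite{Sh1}. The local argument of Section \ref{localsec} adapts that of Mochizuki \cite{Moc}; see also Abrashkin \cite{Abr}. Proposition \ref{pclosed} belongs to the theory of Kuz'min and Wingberg (\cite{Win}, \cite[Chapter X, \S9]{NSW}), and we include a proof in the generality that we need.

\section{Future work}

The main question is whether bounded distortion is automatic. It cannot be proved one decomposition group at a time, because non-isomorphic $p$-adic fields can have isomorphic absolute Galois groups \cite{JR}. Without it, the linear map that compares our two period spaces may have transcendental entries, and the Waldschmidt--Roy bound no longer applies.

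It would also be interesting to treat the pro-$p$ groups in which some decomposition group has finite index, such as that of $\Q(\mu_p)$ for a regular prime $p$ with ramification only at $p$.

\section{Notation}

The prime $p$ is fixed, and all homomorphisms of topological groups are continuous. We write $\log$ for the Iwasawa logarithm on $\Qb_p^\times$, so that $\log p=0$, and $\ord$ for the valuation with $\ord p=1$. For a number field $L$ we put
\[X_L=\Hom(L,\Qb)=\Hom_{\Q_p\text{-alg}}(L\otimes\Q_p,\Qb_p).\]
The group $\Gamma$ acts transitively on $X_L$, and $\Gamma_\tau=\Gal(\Qb/\tau L)$ is the stabilizer of $\tau$. The local degree at a place $v\mid p$ is $n_v$. For an infinite algebraic extension $\Omega$ of $\Q$, the field $\Omega_w$ is the union of the completions at $w$ of the number fields in $\Omega$. The absolute Galois group of a field $F$ is $G_F$.

\chapter{Periods of Artin Representations}

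\section{Units and their logarithms}

Let $\overline{\Z}$ be the ring of all algebraic integers, and set
\[\cU=\Qb\otimes_\Z\overline{\Z}[1/p]^\times,\qquad \cU_0=\Qb\otimes_\Z\overline{\Z}^\times.\]
We write these $\Qb$-vector spaces additively and let $\Gamma$ act through the second factor. The maps $\log$ and $\ord$ extend $\Qb$-linearly to $\cU$. For an Artin representation $W$ over $\Qb$, put
\[U(W)=\Hom_\Gamma(W,\cU),\qquad U_0(W)=\Hom_\Gamma(W,\cU_0).\]

\begin{lem}\label{dirichlet}
The map $h\mapsto\ord\circ h$ gives an exact sequence
\[0\to U_0(W)\to U(W)\to(W^*)^\Delta\to0,\]
and $\dim U_0(W)=\dim W^c-\dim W^\Gamma$.
\end{lem}

\begin{proof}
Let $W$ factor through $\Gal(M/\Q)$. Since the class number is finite, the valuations above $p$ identify the quotient of $\Qb\otimes\cO_M[1/p]^\times$ by $\Qb\otimes\cO_M^\times$ with the permutation representation on the places above $p$. By Dirichlet's theorem, the sum of $\Qb\otimes\cO_M^\times$ and the trivial representation is the permutation representation on the infinite places. Both claims now follow from Frobenius reciprocity.
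\end{proof}

\begin{defn}\label{perdef}
The period space $\Per(W)$ is the $\Qb_p$-subspace of $\Hom_{\Qb}(W,\Qb_p)^2$ spanned by the pairs $(\log\circ h,\ \ord\circ h)$ for $h\in U(W)$. We write $\Per_0(W)$ for the subspace of pairs whose second entry is zero.
\end{defn}

Extend a basis of $U_0(W)$ to a basis of $U(W)$. The added vectors have linearly independent valuations, by Lemma \ref{dirichlet}. Hence $\Per_0(W)$ is spanned by the pairs coming from $U_0(W)$, and
\begin{equation}\label{per0}
\dim\Per_0(W)\le\dim W^c.
\end{equation}

\section{A Torelli theorem}

\begin{thm}\label{torelli}
Let $W$ and $W'$ be nontrivial irreducible Artin representations with $\dim W^c\le\frac12\dim W$ and $W^\Delta\ne0$. Suppose that $T\colon W\to W'$ is a $\Qb$-linear isomorphism with $T^*\Per(W')=\Per(W)$. Then $W\simeq W'$ as representations of $\Gamma$.
\end{thm}

\begin{proof}
Suppose not. Put
\[n=\dim W,\quad r=\dim W^c,\quad r'=\dim W'^c,\quad s=\dim W^\Delta,\quad\rho=\min(r,r').\]
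Projecting the period spaces to their second entries shows that $T^*$ identifies $(W'^*)^\Delta$ with $(W^*)^\Delta$. By Lemma \ref{dirichlet}, the $\Qb$-vector space
\[Z=\{(h,h')\in U(W)\oplus U(W')\ :\ \ord\circ h=\ord\circ h'\circ T\}\]
therefore has dimension $\ell=r+r'+s$. Consider the bilinear form on $W\times Z$ given by
\[B\bigl(y,(h,h')\bigr)=\log\bigl(h(y)-h'(Ty)\bigr).\]

First we bound its rank from above. For $z\in Z$, the pair $(B(\cdot,z),0)$ is the difference of an element of $\Per(W)$ and an element of $T^*\Per(W')$. It thus lies in $\Per_0(W)=T^*\Per_0(W')$. By \eqref{per0}, the matrix of $B$ has rank at most $\rho$ over $\Qb_p$.

Now we bound it from below. Suppose that $B(y,(h,h'))=0$ with $y\ne0$. By Fact \ref{brumer}, the element $h(y)-h'(Ty)$ is fixed by $\Gamma$. But $h(y)$ lies in the $W$-isotypic part of $\cU$ and $h'(Ty)$ lies in the $W'$-isotypic part, and $W$, $W'$ and the trivial representation are pairwise non-isomorphic. So $h(y)=h'(Ty)=0$, and irreducibility gives $h=0$ and $h'=0$. Corollary \ref{roycor} now shows that the rank is at least $n\ell/(n+\ell)$.

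Together the two bounds say that $\ell(n-\rho)\le\rho n$. However, $\ell\ge2\rho+s>2\rho$ and $n-\rho\ge n/2$, so that $\ell(n-\rho)>\rho n$. This is a contradiction.
\end{proof}

\begin{rem}
In our applications $r=r'=n/2$. If $s$ were zero the two bounds would coincide, and there would be no contradiction. This is why we need places above $p$ that split.
\end{rem}

\chapter{$\Z_p$-Extensions and Monomial Representations}

To use Theorem \ref{torelli} we need many irreducible Artin representations whose construction involves no new ramification outside $p$. We will induce them from layers of $\Z_p$-extensions.

\section{A review of class field theory}

For a number field $L$, let $H(L)=\Hom(G_L,\Q_p)$. Let $A(L)$ be the pro-$p$ completion of $(L\otimes\Q_p)^\times$, tensored with $\Q_p$, and let $P(L)\subseteq A(L)$ be the subspace spanned by $\cO_L[1/p]^\times$.

\begin{fact}\label{cft}
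Composition with the local reciprocity maps at the places above $p$ identifies $H(L)$ with the annihilator of $P(L)$ in $A(L)^*$. Moreover
\[\dim H(L)=r_2(L)+1+\delta(L),\]
where $r_2(L)$ is the number of complex places and $\delta(L)$ is the dimension of the kernel of $\Q_p\otimes\cO_L^\times\to A(L)$.
\end{fact}

Indeed, a homomorphism from the id\`ele class group to $\Q_p$ kills the archimedean components and the local units away from $p$, and the class group is finite. See \cite[\S13.1]{Was}.

For $v\mid p$, let $H_v\subseteq H(L)$ be the subspace of homomorphisms that vanish on the decomposition groups at $v$. Its codimension is at most $n_v+1$.

\section{Primitive homomorphisms}

A field isomorphism $\sigma\colon L\to L'$ induces an isomorphism $\sigma_*\colon H(L)\to H(L')$. In particular, $\psi\in H(L)$ and $\tau\in X_L$ give a homomorphism $\psi_\tau=\tau_*\psi\colon\Gamma_\tau\to\Q_p$. Two homomorphisms from a profinite group to $\Q_p$ that agree on an open subgroup are equal. We may therefore compare the $\psi_\tau$ by restricting them to any open normal subgroup $N\subseteq\Gamma$ that acts trivially on $X_L$. Conjugation by $\gamma\in\Gamma$ sends $\psi_\tau|_N$ to $\psi_{\gamma\tau}|_N$.

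\begin{defn}
We call $\psi\in H(L)$ primitive if the $\psi_\tau|_N$, for $\tau\in X_L$, are pairwise distinct. Equivalently, the stabilizer of $\psi_\tau|_N$ in $\Gamma$ is exactly $\Gamma_\tau$.
\end{defn}

\begin{lem}\label{rigid}
If $\psi$ is primitive and $\sigma_1,\sigma_2\colon L\to L'$ are isomorphisms with $\sigma_{1*}\psi=\sigma_{2*}\psi$, then $\sigma_1=\sigma_2$.
\end{lem}

\begin{proof}
For $\tau'\in X_{L'}$ we have $\psi_{\tau'\sigma_1}=\psi_{\tau'\sigma_2}$, so $\tau'\sigma_1=\tau'\sigma_2$.
\end{proof}

\begin{lem}\label{primitive}
Let $L$ be totally imaginary of degree $d$. The elements of $H(L)$ that are not primitive lie in finitely many subspaces, each of codimension at least $d/4$.
\end{lem}

\begin{proof}
If $\psi$ is not primitive, the stabilizer of $\psi_\tau|_N$ is $\Gamma_0=\Gal(\Qb/\tau L_0)$ for a proper subfield $L_0\subset L$. Since $H^2(\Gamma_0/N,\Q_p)=0$, the homomorphism $\psi_\tau|_N$ extends to $\Gamma_0$. So $\psi$ lies in the image of $H(L_0)$. There are finitely many $L_0$, and $\delta(L_0)\le\delta(L)$ by the definition of $\delta$. By Fact \ref{cft}, the image of $H(L_0)$ has codimension at least
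\[r_2(L)-r_2(L_0)\ge d/2-d/4.\qedhere\]
\end{proof}

Call a place $v\mid p$ of $L$ \emph{small} if $n_v\le d/17$. If $v_1$ and $v_2$ are small, possibly equal, then
\begin{equation}\label{small}
\operatorname{codim}(H_{v_1}\cap H_{v_2})\le4d/17<d/4 .
\end{equation}
A vector space over $\Q_p$ is not a finite union of proper subspaces. So for totally imaginary $L$, the space $H_{v_1}\cap H_{v_2}$ contains primitive elements.

\section{Monomial representations}

Let $M/L$ be a finite abelian extension and $\chi\colon\Gal(M/L)\to\Qb^\times$ a character. The group $\Gal(M/L)$ acts freely on $X_M$ from the right, commuting with $\Gamma$. Set
\[W_\chi=\{y\in\Qb[X_M]\ :\ yg=\chi(g)y\text{ for all }g\in\Gal(M/L)\}.\]
This is a direct summand of the $\Gamma$-module $\Qb[X_M]$. It is a direct sum of lines indexed by $X_L$. The group $\Gamma$ permutes the lines as it permutes $X_L$, and $\Gamma_\tau$ acts on the line indexed by $\tau$ through the transported character $\tau_*\chi$.

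Given a surjection $\psi\colon G_L\to\Z_p$ and $m\ge1$, let $\chi_m=\zeta_{p^m}^{\psi}$, where $\zeta_{p^m}$ is a fixed primitive $p^m$-th root of unity. Write $W(\psi,m)=W_{\chi_m}$. Its isomorphism class does not depend on the field $M$ used to define it.

\begin{lem}\label{monomial}
Let $L$ be totally imaginary of degree $d$, and let $\psi\colon G_L\to\Z_p$ be surjective and primitive.
\begin{description}
\item[(1)] For large $m$, the representations $W(\psi,m)$ are irreducible, nontrivial and pairwise non-isomorphic.
\item[(2)] $\dim W(\psi,m)=d$ and $\dim W(\psi,m)^c=d/2$.
\item[(3)] If $\psi\in H_v$ for some $v\mid p$, then $W(\psi,m)^\Delta\ne0$.
\end{description}
\end{lem}

\begin{proof}
For large $m$ the $\psi_\tau|_N$ are distinct modulo $p^m$. Then $N$ acts on the $d\ge2$ lines by distinct characters, and $\Gamma$ permutes the lines transitively. This gives irreducibility. If $\psi_\tau(N)=p^e\Z_p$, where $e$ does not depend on $\tau$, these characters have order $p^{m-e}$, which determines $m$. This proves (1).

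Part (2) holds because $c$ has no fixed point on $X_L$. For (3), choose $\tau$ inducing $v$. Then $\Delta\cap\Gamma_\tau$ acts trivially on the line indexed by $\tau$. The sum of the $\Delta$-orbit of a nonzero vector in that line is nonzero and $\Delta$-invariant.
\end{proof}

Finally, we describe the units of a permutation representation. For $u\in\cO_M[1/p]^\times$, let $h_u\colon\Qb[X_M]\to\cU$ be the map $\tau\mapsto1\otimes\tau(u)$. The invariants of $\Gal(\Qb/\tau M)$ in $\cU$ are $\Qb\otimes\tau(\cO_M[1/p]^\times)$, and similarly for $\cU_0$. Hence
\begin{equation}\label{hu}
U(\Qb[X_M])=\langle h_u:u\in\cO_M[1/p]^\times\rangle,\qquad U_0(\Qb[X_M])=\langle h_u:u\in\cO_M^\times\rangle .
\end{equation}

\chapter{The Local--Global Principle}

\section{Rich extensions}

Our arguments use only three properties of $K_S$.

\begin{defn}
A Galois extension $\Omega$ of a number field $K$ is $p$-rich if the following hold.
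\begin{description}
\item[(R1)] $\Omega$ contains $\mu_{2p}$.
\item[(R2)] For each number field $L$ between $K$ and $\Omega$, every finite Galois $p$-extension of $L$ unramified outside $p$ and $\infty$ lies in $\Omega$.
\item[(R3)] Each place of $K$ above $p$ has infinitely many extensions to $\Omega$.
\end{description}
\end{defn}

By (R1) and (R3), every sufficiently large finite Galois subextension $L/K$ is totally imaginary, and all its places above $p$ are small. By (R2), we have $H(L)=\Hom(\Gal(\Omega/L),\Q_p)$ for every finite subextension $L$.

For the rest of this chapter $\Omega/K$ and $\Omega'/K'$ are $p$-rich, and $\alpha\colon G\to G'$ is locally geometric at $p$. For a finite subextension $L$, we write $L'$ for the fixed field of $\alpha(\Gal(\Omega/L))$. We write $\psi'=\psi\circ\alpha^{-1}$ for $\psi\in H(L)$, and likewise for characters.

\section{Matching the periods}

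For one place $w$ of $\Omega$ above each $p$-adic place of $K$, choose $\iota_w\colon\Omega_w\to\Omega'_{w'}$ inducing $\alpha|_{D_w}$. Put $\iota_{gw}=\alpha(g)\iota_wg^{-1}$. This is well defined, and the product of these maps is an $\alpha$-equivariant isomorphism
\[\prod_{w\mid p}\Omega_w\longrightarrow\prod_{w'\mid p}\Omega'_{w'}.\]
Taking invariants under $\Gal(\Omega/L)$ gives a $\Q_p$-algebra isomorphism
\[\iota_L\colon L\otimes\Q_p\to L'\otimes\Q_p .\]
In particular, $L$ and $L'$ have the same degree.

\begin{prop}\label{match}
Let $M/L$ be an abelian extension of finite subextensions of $\Omega/K$, and let $\chi$ be a character of $\Gal(M/L)$. There is a $\Qb$-linear isomorphism $T\colon W_\chi\to W_{\chi'}$ with $T^*\Per(W_{\chi'})=\Per(W_\chi)$.
\end{prop}

\begin{proof}
Local reciprocity maps are compatible with isomorphisms of local fields. So the isomorphism $A(M)\to A(M')$ induced by $\iota_M$ identifies the linear form attached to $\psi\in H(M)$ with the one attached to $\psi'$. Taking annihilators and using Fact \ref{cft}, we find that it carries $P(M)$ onto $P(M')$.

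The bijection $X_M\to X_{M'}$ given by $\tau\mapsto\tau\circ\iota_M^{-1}$ extends linearly to a map $T\colon\Qb[X_M]\to\Qb[X_{M'}]$. It respects the right actions, and so sends $W_\chi$ onto $W_{\chi'}$.

The map
\[a\longmapsto\bigl((\log\tau a)_{\tau\in X_M},\ (\ord\tau a)_{\tau\in X_M}\bigr)\]
on $(M\otimes\Q_p)^\times$ extends to a $\Q_p$-linear map $\lambda_M$ on $A(M)$, and $T^*\circ\lambda_{M'}\circ\iota_M=\lambda_M$. By \eqref{hu}, the space $\Per(\Qb[X_M])$ is spanned by $\lambda_M(P(M))$. Therefore
\[T^*\Per(\Qb[X_{M'}])=\Per(\Qb[X_M]).\]
The period space of a direct summand is obtained by restriction, so the proposition follows.
\end{proof}

Note that $T$ is not known to commute with $\Gamma$. What matters is that its entries are algebraic.

\section{From periods to fields}

\begin{prop}\label{level}
Let $L/K$ be a finite Galois subextension such that $L$ and $L'$ are totally imaginary and $L$ has a small place $v$. There is an isomorphism $\sigma\colon L\to L'$ with $\sigma g=\alpha(g)\sigma$ for all $g\in\Gal(L/K)$.
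\end{prop}

\begin{proof}
Let $\psi\in H_v$ be such that both $\psi$ and $\psi'$ are primitive. We claim that $\sigma_*\psi=\psi'$ for some isomorphism $\sigma\colon L\to L'$.

Rescale $\psi$ so that its image is $\Z_p$, and choose $N$ acting trivially on both $X_L$ and $X_{L'}$. Take $m$ so large that Lemma \ref{monomial}(1) applies to $\psi$ and $\psi'$, and that any two of the finitely many homomorphisms $\psi_\tau|_N$, $\psi'_{\tau'}|_N$ that are congruent modulo $p^m$ are equal. By Lemma \ref{monomial} and Proposition \ref{match}, Theorem \ref{torelli} applies, and gives
\[W(\psi,m)\simeq W(\psi',m).\]
Restricting to $N$, we find $\tau\in X_L$ and $\tau'\in X_{L'}$ with $\psi_\tau|_N=\psi'_{\tau'}|_N$. By primitivity, the stabilizer of this homomorphism is both $\Gamma_\tau$ and $\Gamma_{\tau'}$. Thus $\tau L=\tau'L'$, and $\sigma=\tau'^{-1}\tau$ proves the claim.

By \eqref{small} and Lemma \ref{primitive}, applied to both $L$ and $L'$, the claim covers every $\psi\in H_v$ outside finitely many proper subspaces of $H_v$. There are only finitely many isomorphisms $L\to L'$, and the condition $\sigma_*\psi=\psi'$ is linear in $\psi$. So a single $\sigma$ satisfies it on all of $H_v$.

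Now let $g\in\Gal(L/K)$. We have $g_*H_v=H_{gv}$ and $(g_*\psi)'=\alpha(g)_*\psi'$. Hence $\sigma_1=\alpha(g)\sigma g^{-1}$ satisfies $\sigma_{1*}\psi=\psi'$ on $H_{gv}$. The place $gv$ is also small, so $H_v\cap H_{gv}$ contains a primitive element. On this element $\sigma_*$ and $\sigma_{1*}$ agree, and Lemma \ref{rigid} gives $\sigma_1=\sigma$.
\end{proof}

\begin{thm}\label{lg}
An isomorphism between the Galois groups of two $p$-rich extensions that is locally geometric at $p$ is induced by a unique isomorphism of fields.
\end{thm}

\begin{proof}
For a finite Galois subextension $L/K$, let $\Sigma_L$ be the finite set of isomorphisms $\sigma\colon L\to L'$ with $\sigma g=\alpha(g)\sigma$ for all $g\in\Gal(L/K)$. Such an isomorphism matches corresponding subfields, so the $\Sigma_L$ form an inverse system. They are nonempty for large $L$, by Proposition \ref{level}. The inverse limit is therefore nonempty, and any element of it is an isomorphism $\Omega\to\Omega'$ inducing $\alpha$.

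If $\sigma$ induces $\alpha$, then $\sigma_*\psi=\psi'$ for every $\psi\in H(L)$. For totally imaginary $L$ this determines $\sigma|_L$, by Lemmas \ref{rigid} and \ref{primitive}.
\end{proof}

\chapter{Ramification Filtrations}

We now show that bounded distortion implies local geometricity. The decomposition groups in question are only quotients of local Galois groups, so we must first check that they are large enough.

\section{The completions of a rich extension}

\begin{prop}\label{pclosed}
If $\Omega/K$ is $p$-rich and $w\mid p$, then every element of $\Omega_w$ is a $p$-th power in $\Omega_w$.
\end{prop}

\begin{proof}
Let $a\in\Omega_w^\times$. Choose a finite subextension $L$ containing $\mu_{2p}$, of degree $d$ over $\Q$, such that $v=w|_L$ is small and $a\in L_v$. Choose a primitive $\psi\in H_v$ with image $\Z_p$. Let $F\subset\Omega$ be the layer of degree $p^m$ in the corresponding $\Z_p$-extension of $L$, and let $\mathfrak p=w|_F$. Since $v$ splits completely in $F$, we have $F_{\mathfrak p}=L_v$.

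We first show that, for large $m$, the closure of $\cO_F^\times$ in $F_{\mathfrak p}^\times$ is open. Let $Y\subset X_F$ be the set of the $n_v$ embeddings that induce $\mathfrak p$. They have distinct restrictions to $L$, so they lie in distinct $\Gal(F/L)$-orbits. A nonzero $y\in\Qb[Y]$ therefore has a nonzero projection $y_j$ to each summand $W(\psi,j)$ of $\Qb[X_F]$ with $j\le m$.

Let $j_0$ be such that Lemma \ref{monomial}(1) holds for $j\ge j_0$. Using the projections, regard
\[Z=\bigoplus_{j_0\le j\le m}U_0(W(\psi,j))\]
as a subspace of $U_0(\Qb[X_F])$. It has dimension $\ell=(m-j_0+1)d/2$. If $h=(h_j)\in Z$ is nonzero, the terms of $h(y)=\sum_jh_j(y_j)$ lie in distinct nontrivial isotypic components and are not all zero. Thus $\log h(y)\ne0$ by Fact \ref{brumer}. By Corollary \ref{roycor}, the form $(y,h)\mapsto\log h(y)$ has rank at least $n_v\ell/(n_v+\ell)$. This exceeds $n_v-1$ once $\ell\ge n_v^2$.

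For such $m$, \eqref{hu} shows that the vectors $(\log\tau u)_{\tau\in Y}$ with $u\in\cO_F^\times$ span $\Qb_p^{\,Y}=F_{\mathfrak p}\otimes_{\Q_p}\Qb_p$. So the logarithms of the units span $F_{\mathfrak p}$ over $\Q_p$, as required.

Now let $\mathcal G$ be the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $\mathfrak p$. By class field theory and what we have just proved, $\mathcal G^{ab}$ is finite. Let $M$ be the fixed field of the closed commutator subgroup $\mathcal G_1$. The principal ideal theorem \cite[VI.7.6]{ANT}, applied to the finite quotients of $\mathcal G$, says that the transfer $\mathcal G^{ab}\to\mathcal G_1^{ab}$ is trivial.

Transfer corresponds to the inclusion of id\`eles. Hence the id\`ele of $F$ that is $a$ at $\mathfrak p$ and $1$ elsewhere becomes trivial in
\[\mathcal G_1^{ab}/p=\mathbb A_M^\times\Big/M^\times\,(\mathbb A_M^\times)^p\prod_{\mathfrak q\nmid\mathfrak p\infty}\cO_{\mathfrak q}^\times .\]
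So there is $b\in M^\times$ such that $b/a$ is a $p$-th power at each place above $\mathfrak p$, and the valuation of $b$ is divisible by $p$ at every other finite place. Then $M(b^{1/p})/M$ is unramified outside $p$. Applying (R2) twice gives $b^{1/p}\in\Omega$, and so $a$ is a $p$-th power in $\Omega_w$.
\end{proof}

\section{Recovering the local field}\label{localsec}

\begin{prop}\label{local}
Let $\cE/E_0$ and $\cE'/E_0'$ be Galois extensions of finite extensions of $\Q_p$, with groups $D$ and $D'$. Suppose that $\cE$ and $\cE'$ contain $\mu_p$ and that all their elements are $p$-th powers. Let $\beta\colon D\to D'$ be an isomorphism such that
\[\beta(D^{u+C})\subseteq D'^{u},\qquad\beta^{-1}(D'^{u+C})\subseteq D^u\]
for all $u\ge0$. Then $\beta$ is induced by a $\Q_p$-algebra isomorphism $\cE\to\cE'$.
\end{prop}

\begin{proof}
Let $E/E_0$ run over the finite Galois subextensions of $\cE$. Put $D_E=\Gal(\cE/E)$, and let $E'$ be the fixed field of $\beta(D_E)$. The field $\cE$ has no cyclic extension of degree $p$, so it contains the maximal pro-$p$ extension of $E$. Local class field theory thus identifies the maximal abelian pro-$p$ quotient of $D_E$ with the pro-$p$ completion of $E^\times$.

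We begin by recovering the additive group with its topology. Let $\nu$ and $\nu'$ be the valuations of $\cE$ and $\cE'$ normalized on $E_0$ and $E_0'$. Put
\[\delta_E=\int_0^\infty\Bigl(1-\frac1{\#\Gal(E/E_0)^t}\Bigr)\,dt .\]
The hypothesis gives $\#\Gal(E'/E_0')^t\ge\#\Gal(E/E_0)^{t+C}$, and symmetrically. Hence $|\delta_E-\delta_{E'}|\le C$.

Let $e$ be the ramification index of $E/E_0$, and let $\Psi$ be its Herbrand function from upper to lower numbering. For large $u$ we have $\Psi(u)=e(u-\delta_E)$ and $D^u=D_E^{\Psi(u)}$. Reciprocity matches upper ramification groups with higher unit groups \cite[Chapters IV and XV]{Ser}. So for large $u$, the logarithm identifies the image of $D^u$ in the completion of $E^\times$ with the lattice
\[\{x\in E:\nu(x)\ge u-\delta_E\}.\]

It follows that $\beta$ induces a $\Q_p$-linear isomorphism $\theta_E\colon E\to E'$, and that
\begin{equation}\label{bounded}
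|\nu'(\theta_Ex)-\nu(x)|\le2C
\end{equation}
for all nonzero $x$ with $\nu(x)$ large. Applying this to $p^kx$ for large $k$ shows first that $\nu(p)=\nu'(p)$, and then that \eqref{bounded} holds for every nonzero $x\in E$.

The maps $\theta_E$ are compatible as $E$ grows, because inclusions of fields correspond to transfers. They are also $\beta$-equivariant. They therefore glue to a $\beta$-equivariant $\Q_p$-linear isomorphism $\theta\colon\cE\to\cE'$. The bound \eqref{bounded} is independent of $E$, so $\theta$ extends to a homeomorphism between the completions $\widehat\cE$ and $\widehat{\cE'}$.

Next we recover the multiplication. Let $\mathcal H_E=H^1(D_E,\widehat\cE)$ be the continuous cohomology group, an $E$-vector space. By Fact \ref{tate}(1), inflation embeds it in $H^1(G_E,\mathbb C_p)$, which has dimension one over $E$. Each $\phi\in\Hom(D_E,\Q_p)$ has a class $[\phi]\in\mathcal H_E$. The space $\Hom(D_E,\Q_p)$ has dimension $[E:\Q_p]+1$, and by Fact \ref{tate}(3) the kernel of $\phi\mapsto[\phi]$ has dimension at most one. Hence $\mathcal H_E\ne0$, and every element of it has the form $[\phi]$.

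The pair $(\beta,\theta)$ induces an isomorphism $\Theta\colon\mathcal H_E\to\mathcal H_{E'}$. Since $\theta$ is $\Q_p$-linear,
\[\Theta(a[\phi])=\theta(a)\,[\phi\circ\beta^{-1}]\qquad(a\in E).\]
By equivariance, $\theta(1)$ is a nonzero element of $E_0'$. Put $\iota=\theta/\theta(1)$. Then $\Theta(a\xi)=\iota(a)\Theta(\xi)$ for all $a\in E$ and all $\xi\in\mathcal H_E$. Computing $\Theta(ab\xi)$ in two ways, with $\xi\ne0$, gives $\iota(ab)=\iota(a)\iota(b)$. So $\iota\colon\cE\to\cE'$ is a $\beta$-equivariant isomorphism of $\Q_p$-algebras.
\end{proof}

\chapter{Applications to Arithmetic Curves}

\section{The main theorem}

\begin{thm}\label{main}
Let $\alpha$ be an isomorphism between the Galois groups of two $p$-rich extensions. The following are equivalent.
\begin{description}
\item[(1)] $\alpha$ is geometric.
\item[(2)] $\alpha$ is locally geometric at $p$.
\item[(3)] $\alpha$ has bounded distortion at $p$.
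\end{description}
The field isomorphism in \textup{(1)} is unique.
\end{thm}

\begin{proof}
A geometric isomorphism satisfies (3) with $C=0$. Propositions \ref{pclosed} and \ref{local} show that (3) implies (2). The rest is Theorem \ref{lg}.
\end{proof}

\begin{cor}\label{hasse}
Let $\Omega/K$ be $p$-rich with group $G$, and suppose that $K$ is totally imaginary. Let $\alpha$ be an automorphism of $G$ whose restriction to each $D_w$ with $w\mid p$ is conjugation by some $g_w\in G$. Then $\alpha$ is inner.
\end{cor}

\begin{proof}
Choose one $w$ above each $p$-adic place of $K$. The rule $gw\mapsto\alpha(g)g_ww$ is a matching, and $\alpha|_{D_w}$ is induced by $g_w\colon\Omega_w\to\Omega_{g_ww}$. So $\alpha$ is locally geometric at $p$, and hence is induced by an automorphism $\sigma$ of $\Omega$ that preserves $K$.

For $\psi\in H(K)$, the homomorphisms $\psi$ and $\psi\circ\alpha$ agree on every $D_w$, so they are equal by Fact \ref{cft}. Thus $\sigma|_K$ acts trivially on $H(K)$. Lemmas \ref{rigid} and \ref{primitive} give $\sigma|_K=\mathrm{id}$, that is, $\sigma\in G$.
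\end{proof}

\section{Two examples}

It remains to check that the extensions of the introduction are rich. Let $S$ be any set of places of $K$ containing those above $p$ and $\infty$.

\begin{prop}\label{KS}
The extension $K_S/K$ is $p$-rich.
\end{prop}

\begin{proof}
Conditions (R1) and (R2) are clear. Let $B_m$ be the Hilbert class field of $\Q(\mu_{p^m})$, and let $h_m$ be the class number of $\Q(\mu_{p^m})$. The field $B_m$ is Galois over $\Q$, and $KB_m\subseteq K_S$.

The prime of $\Q(\mu_{p^m})$ above $p$ is principal, so it splits completely in $B_m$. The decomposition groups at $p$ thus have index $h_m$ in $\Gal(B_m/\Q)$. Each place of $K$ above $p$ therefore has at least $h_m/[K:\Q]$ extensions to $KB_m$. Since $h_m\to\infty$ \cite[Theorem 4.20]{Was}, this proves (R3).
\end{proof}

\begin{prop}\label{prop}
Suppose that $K$ is totally imaginary and contains $\mu_p$, and that $n_v<\frac12[K:\Q]$ for every $v\mid p$. Then the maximal pro-$p$ subextension of $K_S/K$ is $p$-rich.
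\end{prop}

\begin{proof}
Again (R1) and (R2) are clear. By Fact \ref{cft},
\[\dim H(K)\ge\tfrac12[K:\Q]+1>n_v+1,\]
so $H_v\ne0$. Thus $v$ splits completely in some $\Z_p$-extension of $K$, which gives (R3).
\end{proof}

\appendix
\chapter{Background Results}

\section{$p$-adic transcendence}

Let $\mathcal L\subset\Qb_p$ be the $\Qb$-vector space spanned by $1$ and the logarithms of nonzero algebraic numbers. Both facts below are recalled in this form in \cite[\S2]{Mak}.

\begin{fact}[Baker, Brumer \cite{Bru}]\label{brumer}
The kernel of $\log\colon\Qb\otimes_\Z\Qb^\times\to\mathcal L$ is the line spanned by $1\otimes p$.
\end{fact}

\begin{fact}[Waldschmidt \cite{Wal}, Roy {\cite[Corollary 1]{Roy}}]\label{roy}
Let $\mathbf M$ be an $n\times\ell$ matrix with entries in $\mathcal L$, where $n,\ell>0$. Let $\vartheta$ be the least ratio $\ell'/n'$, with $0<n'\le n$ and $0\le\ell'\le\ell$, for which there are $P\in GL_n(\Qb)$ and $Q\in GL_\ell(\Qb)$ such that
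\[P\mathbf MQ=\begin{pmatrix}\mathbf M'&0\\ *&*\end{pmatrix}\]
with $\mathbf M'$ of size $n'\times\ell'$. Then $\mathbf M$ has rank at least $n\vartheta/(1+\vartheta)$.
\end{fact}

\begin{cor}\label{roycor}
Let $V$ and $Z$ be $\Qb$-vector spaces of dimensions $n,\ell>0$, and let $B\colon V\times Z\to\mathcal L$ be $\Qb$-bilinear. Suppose that $B(y,z)\ne0$ whenever $y\ne0$ and $z\ne0$. Then the matrix of $B$ has rank at least $n\ell/(n+\ell)$ over $\Qb_p$.
\end{cor}

\begin{proof}
No matrix $P\mathbf MQ$ has a zero entry. So $\ell'=\ell$ in every block decomposition, and $\vartheta=\ell/n$.
\end{proof}

\section{Galois cohomology of $\mathbb C_p$}

\begin{fact}[Ax \cite{Ax}, Tate {\cite[\S3]{Tat}}, Sen \cite{Sen}]\label{tate}
Let $E$ be a finite extension of $\Q_p$.
\begin{description}
\item[(1)] For an algebraic extension $\cE$ of $E$, the fixed field of $G_{\cE}$ in $\mathbb C_p$ is the completion of $\cE$.
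\item[(2)] The continuous cohomology group $H^1(G_E,\mathbb C_p)$ has dimension one over $E$.
\item[(3)] A homomorphism $G_E\to\Q_p$ that is nontrivial on inertia has nonzero class in $H^1(G_E,\mathbb C_p)$.
\end{description}
\end{fact}

\renewcommand{\bibname}{References}
\end{document}
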